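# Granular Identification of Exponential Random Graph Models from a Single Network

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exponential random graph models are usually fitted to one network, although many parameter values share the same Erdős–Rényi graph limit. We determine which dense models can be estimated consistently. The method carries granular instrumental variables over to networks: share-weighted shocks to other links move the regressors of each link, with a strength measured by a Herfindahl index. First, a consistent estimator exists if and only if the vectors counting the edges, two-stars and triangles of the model's motifs are linearly independent. Second, under this condition pseudo-likelihood is $\sqrt n$-consistent in the number of nodes at every parameter value, including phase transitions and negative interactions. Third, for almost all parameters with nonnegative interactions, three explicit numbers describe everything that can be learned. Fourth, at these parameters we derive the limiting distributions of pseudo-likelihood and maximum likelihood. In the model with edges, two-stars and triangles, pseudo-likelihood is efficient, but its usual standard error for the triangle coefficient is too small by the factor $\sqrt3$.

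*JEL Classifications:* C13, C26, C31, D85

## 1. Introduction

Exponential random graph models (ERGMs) are a standard tool for measuring how the links of a network affect one another. They go back to Frank and Strauss (1986), and Mele (2017) obtains a directed version as the long-run law of a network formation game. The data typically consist of one network. Whether that suffices for consistent estimation has, to our knowledge, remained open even for the model with edges, two-stars and triangles. We answer the question for every dense ERGM built from finitely many subgraph counts.

**Estimation from one network.** Bhamidi, Bresler and Sly (2011) and Chatterjee and Diaconis (2013) show that an ERGM with nonnegative interactions resembles an Erdős–Rényi graph to first order. The graph limit then reveals one number, however many parameters the model has. Shalizi and Rinaldo (2013) raise further doubts about consistency.

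The closest positive result is that of Mukherjee and Xu (2023). They estimate both parameters of the two-star model through a mixture representation special to that model. Bresler and Nagaraj (2018) test the two-star model against independence. Deb (2025) gives marginal limit theorems for pseudo-likelihood, with the other coefficients known. Schweinberger and Stewart (2020) obtain consistency when dependence is confined to known blocks. For Ising models, Chatterjee (2007), Ghosal and Mukherjee (2020) and Dagan et al. (2021) analyze pseudo-likelihood from one sample, and the last paper expresses the error through a Frobenius norm.

**Granular instruments.** Gabaix and Koijen (2024) instrument an aggregate with the share-weighted idiosyncratic shocks of its components. Banafti and Lee (2022) develop this idea for large cross-sections. They remove the common component and show that the strength of what remains is governed by the Herfindahl index of the shares. Hahn et al. (2026) and Ramachandran (2026) give further theory for linear panels.

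In an ERGM, the regressors of each link are aggregates of other links. Their common component can be collinear with the intercept, and each Herfindahl index is only of order $1/n$. A single such instrument would be weak. A network, however, contains about $n^2/2$ aggregates, so the indices add up to order $n$. This calculation needs no knowledge of the phase diagram, which is largely unknown for negative interactions.

**Contributions.** First, we prove $\sqrt n$-consistency at all parameter values under a combinatorial rank condition (Theorem 1). Second, we obtain limiting distributions and the efficiency bound at regular parameters (Theorem 2). Third, we determine exactly which regular parameters can be told apart (Theorem 3). It follows that the rank condition is also necessary, so that no model with four or more parameters admits a consistent estimator (Corollary 1).

**Notation.** The letters $e,f,h$ denote unordered pairs of nodes in $\{1,\dots,n\}$, and $N=\binom n2$. We write $e\sim f$ if the two pairs share exactly one node. In that case $e\triangle f$ is the pair that closes the triangle. For a function $F$ on $\{0,1\}^N$, let
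$$\partial_eF=F|_{x_e=1}-F|_{x_e=0},\qquad \nabla F=(\partial_eF)_e .$$
The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$. The vector of ones is $\iota$, and $\Lambda(y)=1/(1+\exp(-y))$. Positive constants $c,C$ do not depend on $n$ and may change between lines.

## 2. Model

Fix nonisomorphic simple graphs $H_1,\dots,H_K$ without isolated vertices, called motifs, where $H_1$ is a single edge. Motif $H_k$ has $|H_k|$ vertices, $m_k$ edges, $w_k$ two-stars (pairs of edges sharing a vertex) and $\tau_k$ triangles. For a network $x\in\{0,1\}^N$, let
$$T_k(x)=n^{2-|H_k|}\,\#\{\text{injective homomorphisms from }H_k\text{ to }x\},\qquad t_k=T_k/n^2 .$$
We observe one draw $X$ from
$$P_\beta(x)\propto\exp\{\beta'T(x)\},\qquad \beta\in\mathbb R^K. \tag{1}$$

Let $\Delta$ be the $N\times K$ matrix with entries $\partial_eT_k$. Given the other links, $X_e=1$ with probability $\pi_e=\Lambda((\Delta\beta)_e)$. The idiosyncratic shock is $u_e=X_e-\pi_e$, with conditional variance $s_e=\pi_e(1-\pi_e)$. Conditioning on the other links gives, for every $F$,
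$$E[u_eF]=E[s_e\,\partial_eF]. \tag{2}$$

The pseudo-likelihood estimator $\hat\beta$ of Strauss and Ikeda (1990) is the logistic regression of $X$ on $\Delta$. It maximizes the concave function
$$\ell(\beta)=\sum_e\big\{X_e(\Delta\beta)_e-\log\big(1+\exp(\Delta\beta)_e\big)\big\}.$$
The maximum likelihood estimator is denoted by $\tilde\beta$.

## 3. Granular Instruments for Links

**The two-star case.** Suppose first that $K=2$ and $H_2$ is a two-star. The regressor is $\partial_eT_2=2n^{-1}\sum_{f\sim e}X_f$. When the graph limit is constant, this regressor is asymptotically collinear with the intercept. Its granular instrument is $z_e=2n^{-1}\sum_{f\sim e}u_f$. By (2),
$$E[z_e\,\partial_eT_2]=4n^{-2}\sum_{f\sim e}E s_f .$$
This is of exact order $1/n$ at every $\beta$, and its sum over $e$ is of order $n$.

**General motifs.** Let $S_k$ be the symmetric $N\times N$ matrix with entries $\partial_e\partial_fT_k$. For $v\in\mathbb R^K$, put $S_v=\sum_kv_kS_k$. Row $e$ of $S_v$ lists the shares of the other links in the aggregate $(\Delta v)_e$. Define the instrument and the total Herfindahl index by
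$$z(v)=S_vu,\qquad \mathcal H(v)=\|S_v\|_F^2 .$$
The shares are now random and depend on the shocks. Lemma 2 nevertheless shows that $z(v)'\Delta v$ is comparable to $\mathcal H(v)$, up to a controlled error. This bounds $|\Delta v|$ from below. The instrument is needed only for the proof, since the logistic regression exploits the same variation automatically.

## 4. Assumptions

Let $J$ be the $3\times K$ matrix with columns $(m_k,w_k,\tau_k)'$. For $q\in[0,1]$, define
$$\varphi_\beta(q)=\sum_k\beta_kq^{m_k},\qquad L_\beta(q)=2\varphi_\beta(q)-q\log q-(1-q)\log(1-q).$$

**Assumption 1 (Rank).** The matrix $J$ has rank $K$.

**Assumption 2 (Regular parameter).** We have $\beta_2,\dots,\beta_K\ge0$, and $L_\beta$ has a unique maximizer $p$, with $L_\beta''(p)<0$.

Under Assumption 2, put $s=p(1-p)$. Then $p=\Lambda(2\varphi_\beta'(p))$ and $2s\varphi_\beta''(p)<1$. Define
$$a=2\sum_k\beta_kw_kp^{m_k-2},\qquad b=6\sum_k\beta_k\tau_kp^{m_k-3},\qquad \theta(\beta)=(p,a,b),\qquad \rho=1-sa .$$
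Since $w_k\le\binom{m_k}2$, we have $a\le\varphi_\beta''(p)$, so $\rho\in(1/2,1]$.

**Remark 1.** Assumption 2 allows other local maxima, so it is not a weak-dependence condition. For fixed $\beta_2,\dots,\beta_K\ge0$, it fails for at most countably many $\beta_1$. Indeed, ties occur only at kinks of the convex function $\beta_1\mapsto\max L_\beta$. A degenerate maximizer is one of the finitely many roots of $2q(1-q)\varphi_\beta''(q)=1$, and each root determines $\beta_1$.

## 5. Consistency and Limiting Distributions

**Arbitrary parameters.** The first result does not use Assumption 2. All proofs are in the Appendix.

**Theorem 1 (Consistency).** *Let $\Theta\subset\mathbb R^K$ be compact and convex, and let $\hat\beta$ maximize $\ell$ over $\Theta$. The following hold uniformly in $\beta\in\Theta$.*

*(i) For any list of motifs, $J\,\mathrm{diag}(t)(\hat\beta-\beta)\overset p\to0$.*

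*(ii) Under Assumption 1, $\hat\beta-\beta=O_p(n^{-1/2})$.*

*Under Assumption 1, at each $\beta\in\mathbb R^K$ the unconstrained maximizer exists with probability tending to one and has the same rate.*

**Regular parameters.** Write $\beta_-=(\beta_2,\dots,\beta_K)'$. Let $\Gamma$ be the $2\times(K-1)$ matrix with columns $(2w_kp^{m_k-2},\,6\tau_kp^{m_k-3})'$, $k\ge2$. Put
$$\Sigma=\Gamma'\,\mathrm{diag}\Big(\frac{s^2}{\rho},\frac{s^3}2\Big)\Gamma,\qquad
\Omega=\Gamma'\,\mathrm{diag}\Big(2s^2,\frac{3s^3}2\Big)\Gamma,\qquad
\mathcal I=\Gamma'\,\mathrm{diag}\Big(\frac{s^2}{2\rho^2},\frac{s^3}6\Big)\Gamma .$$

**Theorem 2 (Limiting distributions).** *Under Assumptions 1 and 2, with $K\ge2$, the unconstrained estimators satisfy*
$$\sqrt n(\hat\beta_--\beta_-)\overset d\to\mathcal N(0,\Sigma^{-1}\Omega\Sigma^{-1}),\qquad 
\sqrt n(\tilde\beta_--\beta_-)\overset d\to\mathcal N(0,\mathcal I^{-1}).$$
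*For either estimator, the error $v$ satisfies $\sum_kv_km_kp^{m_k-1}=O_p(1/n)$. The model is locally asymptotically normal, with efficient information $\mathcal I$ for $\beta_-$.*

**Remark 2.** Local asymptotic normality shows that the rate in Theorem 1 is optimal. When $K=3$, the matrix $\Gamma$ is invertible and the two variances coincide, so pseudo-likelihood is efficient. Both variances are estimated consistently by substituting $\hat\beta$ for $\beta$ and $t_1$ for $p$.

## 6. Limits of Identification

Two sequences of laws are mutually contiguous if the same sequences of events have vanishing probability under both. No test then separates them with vanishing errors.

**Theorem 3 (What one network reveals).** *Take any list of motifs, and let $\beta$ and $\beta^*$ be regular.*

*(i) If $\theta(\beta)=\theta(\beta^*)$, the Kullback–Leibler divergences between $P_\beta$ and $P_{\beta^*}$ are bounded in $n$, and the two sequences are mutually contiguous.*

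*(ii) Otherwise there is a test between them whose two error probabilities tend to zero.*

**Corollary 1 (Characterization).** *Model (1) admits an estimator that is consistent at every $\beta\in\mathbb R^K$ if and only if Assumption 1 holds. If it fails, every regular $\beta$ with $\beta_2,\dots,\beta_K>0$ lies in a set of dimension $K-\operatorname{rank}J$ such that no estimator is consistent at two of its points.*

## 7. Application to Standard Specifications

The column of $J$ belonging to the edge is $(1,0,0)'$. Assumption 1 therefore says that the pairs $(w_k,\tau_k)$, $k\ge2$, are linearly independent.

| Motifs besides the edge | Pairs $(w_k,\tau_k)$ | Consistent estimator |
|---|---|---|
| Triangle | $(3,1)$ | Yes |
| Two-star, triangle | $(1,0),(3,1)$ | Yes |
| Four-cycle, triangle | $(4,0),(3,1)$ | Yes |
| Two-star, three-star | $(1,0),(3,0)$ | No |
| Triangle, four-clique | $(3,1),(12,4)$ | No |
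| Any three or more | Always dependent | No |

In the model with edges, two-stars and triangles, $\beta_3=b/6$. Theorem 2 gives
$$\sqrt n(\hat\beta_3-\beta_3)\overset d\to\mathcal N\big(0,\,1/(6s^3)\big).$$
The usual logistic variance estimates the corresponding entry of $\Sigma^{-1}$, which is $1/(18s^3)$. A nominal 95% interval thus has limiting coverage of about 74% at every regular parameter. Multiplying the standard error by $\sqrt3$ corrects it. Undercoverage of pseudo-likelihood intervals was documented by simulation in van Duijn, Gile and Handcock (2009).

## 8. Concluding Remarks

At regular parameters, the graph limit reveals $p$, the idiosyncratic shocks reveal $a$ and $b$, and nothing further can be learned consistently. The rank condition settles the existence of a consistent estimator for every model of the form (1).

Theorems 2 and 3 do not cover phase transitions or negative interactions, where a nonconstant graph limit may reveal more at particular parameter values. Sparse scalings are also outside the scope of this paper.

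## Appendix

Lemmas 1 and 2 yield Theorem 1. Lemmas 3–6 yield the remaining results.

We begin with elementary bounds. If distinct pairs $e_1,\dots,e_r$ cover $j$ nodes, counting the placements of the other vertices gives
$$0\le\partial_{e_1}\cdots\partial_{e_r}T_k\le Cn^{2-j}. \tag{A.1}$$
Let $\kappa_{ef}$ equal $n^{-1}$ if $e\sim f$, $n^{-2}$ if $e$ and $f$ are disjoint, and $0$ if $e=f$. The row sums of $\kappa$ are bounded. For bounded $\beta$, (A.1) has three consequences.

- The entries of $\Delta$ are bounded, $c\le\pi_e\le1-c$, and $|\partial_f\pi_e|\le C\kappa_{ef}$.
- We have $\|S_k\|\le C$, and each row of $S_k$ has Euclidean norm at most $Cn^{-1/2}$.
- Row $e$ of $\partial_fS_k$ sums to at most $C\kappa_{ef}$, so $\|\partial_fS_k\|\le C/n$.

Let $F^{\oplus f}$ denote $F$ evaluated after flipping $x_f$. The product rule is $\partial_f(FG)=F\partial_fG+G^{\oplus f}\partial_fF$. For a vector function $g$ with $\partial_eg_e=0$ for all $e$, it gives
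$$\partial_f(u'g)=\sum_eu_e\partial_fg_e+g_f-\sum_eg_e^{\oplus f}\partial_f\pi_e. \tag{A.2}$$

The first lemma is a discrete form of the variance bound for Skorokhod integrals, in the spirit of Chatterjee (2007).

**Lemma 1.** *Uniformly in $\beta\in\Theta$, every $g:\{0,1\}^N\to\mathbb R^N$ satisfies*
$$E\Big(u'g-\sum_es_e\partial_eg_e\Big)^2\le C\,E\Big(|g|^2+\sum_f|\partial_fg|^2\Big).$$

**Proof of Lemma 1:** Suppose first that $\partial_eg_e=0$ for all $e$. By (2),
$$E(u'g)^2=\sum_fE[s_fg_f\,\partial_f(u'g)].$$
Insert (A.2). Its last two terms contribute at most
$$E|g|^2+C\,E\sum_{e,f}\kappa_{ef}|g_f|\big(|g_e|+|\partial_fg_e|\big).$$
Since $\partial_fg_e$ is free of $x_e$, a second use of (2) shows that its first term contributes
$$\sum_{e\ne f}E\big[s_e\,\partial_e(s_fg_f)\,\partial_fg_e\big]\le E\sum_{e,f}\big(|\partial_eg_f|+C\kappa_{ef}|g_f|\big)|\partial_fg_e| .$$
Both expressions obey the claimed bound, by $2|yy'|\le y^2+y'^2$ and the bounded row sums of $\kappa$.

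For general $g$, put $\bar g_e=\pi_e\,g_e|_{x_e=0}+(1-\pi_e)\,g_e|_{x_e=1}$. This is free of $x_e$, and checking both values of $X_e$ gives $u_e\bar g_e=u_eg_e-s_e\partial_eg_e$. Moreover,
$$|\partial_f\bar g_e|\le\sum_{y=0,1}\big(|\partial_fg_e|+C\kappa_{ef}|g_e|\big)\big|_{x_e=y}.$$
Because $c\le\pi_e\le1-c$, we have $E[F|_{x_e=y}]\le C\,EF$ for $F\ge0$. Applying the first case to $\bar g$ finishes the proof. ∎

Below, $\zeta$ denotes a nonnegative random variable that does not depend on $v$ and is $O_p(1)$ uniformly in $\beta\in\Theta$. It may change between lines.

**Lemma 2.** *Simultaneously for all $v\in\mathbb R^K$:*

*(i) $|u'\Delta v|\le\zeta\,(|\Delta v|+\sqrt n|v|)$;*

*(ii) $\mathcal H(v)\le\zeta\sqrt n\,|v|\,(|\Delta v|+|v|)$;*

*(iii) $|J\,\mathrm{diag}(t)v|\le C|\Delta v|/n+C\sqrt{\mathcal H(v)/n}+\zeta|v|/n$.*

**Proof of Lemma 2:** Take the Cholesky factorization $\Delta'\Delta+nI=U'U$ and put $G=\Delta U^{-1}$. Then
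$$\|G\|\le1,\qquad \|U^{-1}\|\le n^{-1/2},\qquad |Uv|\le|\Delta v|+\sqrt n|v|.$$
The matrix $M_f=(\partial_f\Delta)U^{-1}$ has norm at most $C/n$, and its row $f$ is zero. Flipping $x_f$ changes $U'U$ into $U'(I+O(1/n))U$. The Cholesky map is smooth near $I$, so $U^{\oplus f}=(I+O(1/n))U$. Hence
$$\partial_fG=M_f+(G\pm M_f)O_f,\qquad \|O_f\|\le C/n, \tag{A.3}$$
for some $K\times K$ matrix $O_f$.

For (i), (A.3) gives $\sum_f\|\partial_fG\|^2\le C$ and
$$\sum_f|(\partial_fG)_{f\cdot}|\le\frac Cn\sum_f|G_{f\cdot}|\le C.$$
Lemma 1, applied to the columns of $G$, gives $u'G=O_p(1)$. Since $u'\Delta v=(u'G)Uv$, part (i) follows.

For (ii), apply Lemma 1 to the columns of $S_kG$. We have $\|S_kG\|\le C$ and $\|\partial_f(S_kG)\|\le C/n$. Row $f$ of $S_k$ is free of $x_f$. By (A.3), row $f$ of $\partial_f(S_kG)$ therefore equals $(S_kM_f)_{f\cdot}$ up to an error of norm at most
$$Cn^{-1}\big(|(S_kG)_{f\cdot}|+n^{-1}\big).$$
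These errors sum to $O(1)$, so
$$u'S_kG=\sum_fs_f(S_kM_f)_{f\cdot}+O_p(1).$$
Multiply by $v_kUv$ and sum over $k$. This gives the relevance relation
$$\Big|z(v)'\Delta v-\sum_fs_f\sum_e(S_v)_{fe}^2\Big|\le\zeta|v||Uv|. \tag{A.4}$$
By (A.1), $\sum_{e,h}(\partial_e\partial_h\partial_fT_k)^2\le C/n$ for each $f$. Lemma 1, applied to row $f$ of $S_k$, thus gives $E(S_ku)_f^2\le C/n$. Hence $|z(v)|\le\zeta\sqrt n|v|$. Part (ii) follows from (A.4), Cauchy–Schwarz and $s_f\ge c$.

For (iii), count each copy of $H_k$ through its edges, its two-stars and its triangles. With sums over ordered pairs and $h=e\triangle f$,
$$\sum_eX_e\partial_eT_k=m_kT_k,\qquad \sum_{e\sim f}X_eX_f(S_k)_{ef}=2w_kT_k,\qquad \sum_{e\sim f}X_eX_fX_h\,\partial_h(S_k)_{ef}=6\tau_kT_k .$$
The first two identities give
$$\Big|\sum_kv_km_kT_k\Big|\le n|\Delta v|,\qquad \Big|\sum_kv_kw_kT_k\Big|\le n^{3/2}\mathcal H(v)^{1/2}.$$
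Since $X_hu_h/(1-\pi_h)=X_h$, the third gives
$$\sum_{e\sim f}X_eX_f(S_k)_{ef}\frac{u_h}{1-\pi_h}=6\tau_kT_k+u'g,\qquad 
g_h=\frac1{1-\pi_h}\sum_{e\triangle f=h}X_eX_f(S_k)_{ef}\big|_{x_h=0}.$$
By (A.1), $g_h$ is bounded and changes by at most $C/n$ when any link is flipped. It is also free of $x_h$. Lemma 1 gives $u'g=O_p(n)$, and therefore
$$\Big|\sum_kv_k\tau_kT_k\Big|\le Cn^{3/2}\mathcal H(v)^{1/2}+\zeta n|v|.$$
Divide the three bounds by $n^2$. ∎

**Proof of Theorem 1:** Put $v=\hat\beta-\beta$. The logistic weights are bounded below on $\Theta$, so
$$0\le\ell(\hat\beta)-\ell(\beta)\le u'\Delta v-c|\Delta v|^2.$$
Lemma 2(i) gives
$$|\Delta v|^2\le\zeta(|\Delta v|+\sqrt n|v|). \tag{A.5}$$
As $v$ is bounded, $|\Delta v|=O_p(n^{1/4})$. Lemma 2(ii) then gives $\mathcal H(v)=O_p(n^{3/4})$, and Lemma 2(iii) proves (i).

Since $\pi_e\ge c$, the network stochastically dominates an Erdős–Rényi graph of density $c$. Hence $\min_kt_k$ exceeds a positive constant with probability tending to one. Under Assumption 1, the left side of Lemma 2(iii) is then at least $c|v|$. Square that inequality, and use Lemma 2(ii) and $|\Delta v|\le Cn|v|$. The result is
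$$|v|^2\le\zeta n^{-1/2}|v|(|\Delta v|+|v|).$$
With probability tending to one, therefore, $\sqrt n|v|\le\zeta|\Delta v|$ for all $v$. Now (A.5) gives $|\Delta v|=O_p(1)$, and (ii) follows.

On the same event $\Delta$ has full column rank, so $\ell$ is strictly concave. Choosing $\Theta$ with $\beta$ in its interior proves the last statement. ∎

From now on $\beta$ is regular. Call a sequence $\beta_n\to\beta$ in $\mathbb R^K$ *admissible* if $\varphi_{\beta_n}'(p)=\varphi_\beta'(p)+O(1/n)$. Lemmas 3–5 hold under $P_{\beta_n}$, for any admissible sequence and all large $n$.

Lemma 3 and the comparison with an independent graph in Lemma 4 follow ideas of Bresler, Nagaraj and Nichani (2024). Related concentration bounds are due to Ganguly and Nam (2024) and Winstein (2025). We prove the forms needed here.

**Lemma 3.** *For each $\eta>0$, $P(\max_e|\pi_e-p|>\eta)\le\exp(-cn)$.*

**Proof of Lemma 3:** Call a graph $\epsilon$-uniform if $|\sum_{i\in\mathcal A,j\in\mathcal B}(x_{ij}-p)|\le\epsilon n^2$ for all node sets $\mathcal A,\mathcal B$. We use Theorems 3.2 and 4.1 of Chatterjee and Diaconis (2013). They imply that, if $\beta_2,\dots,\beta_K\ge0$ and $p$ is the unique maximizer of $L_\beta$, the graph is $\epsilon$-uniform except with probability $C\exp(-c_\epsilon n^2)$. Their model counts all homomorphisms. Passing to injective counts and to $\beta_n$ changes the exponent in (1) by $o(n^2)$ uniformly, so the bound persists.

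Consider an $\epsilon$-uniform graph and a fixed graph $H$ with $m$ edges. The number of injective homomorphisms sending each vertex $y$ into a prescribed set $\mathcal A_y$ is
$$n^{|H|}\Big\{p^m\prod_y\frac{|\mathcal A_y|}n+O(\epsilon+1/n)\Big\}. \tag{A.6}$$
This is the usual counting lemma, proved by replacing the links by $p$ one at a time.

Fix $e=\{i,j\}$, and condition on an $\epsilon$-uniform graph among the other nodes. Let $\mathcal A,\mathcal B$ be the neighborhoods of $i,j$ among those nodes. Let $q_1,q_2,q_{12}$ be the relative sizes of $\mathcal A$, $\mathcal B$ and $\mathcal A\cap\mathcal B$. Copies using both $i$ and $j$ contribute $O(1)$ to $T_k$. By (A.6), the conditional probability of $(\mathcal A,\mathcal B)$ is proportional to
$$\exp\big\{n[\psi(q_1)+\psi(q_2)+O(\epsilon)+o(1)]\big\},\qquad \psi(q)=\sum_k\beta_k\sum_{y\in H_k}q^{d_y}p^{m_k-d_y},$$
where $d_y$ is the degree of $y$ in $H_k$.

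The weighted arithmetic–geometric mean inequality gives $q^dp^{m-d}-p^m\le(d/m)(q^m-p^m)$, with equality when $m=1$. Since $\sum_yd_y=2m_k$ and $\beta_k\ge0$ for $k\ge2$,
$$\psi(q)-\psi(p)\le2\varphi_\beta(q)-2\varphi_\beta(p).$$
The number of pairs $(\mathcal A,\mathcal B)$ with given $(q_1,q_2,q_{12})$ is $\exp\{n\mathsf H+o(n)\}$, where $\mathsf H$ is the entropy of the corresponding $2\times2$ table. This entropy is at most the sum of the two marginal entropies, with equality only if $q_{12}=q_1q_2$.

The continuous function $\psi(q_1)+\psi(q_2)+\mathsf H$ therefore has its unique maximum at $(p,p,p^2)$. There are at most $n^3$ tables. For $\epsilon$ small enough, the table lies in any prescribed neighborhood of that point except with probability $\exp(-cn)$.

By (A.6) again, $\partial_eT_k$ is then as close as we wish to $2m_kp^{m_k-1}$. Thus $\pi_e$ is within $\eta$ of $\Lambda(2\varphi_\beta'(p))=p$. A union bound over $e$ completes the proof. ∎

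**Lemma 4.** *For every $F$, $\operatorname{Var}F\le C\,E|\nabla F|^2+n^{-20}\max F^2$.*

**Proof of Lemma 4:** Give each pair a Poisson clock of rate one. When the clock of $e$ rings, draw a uniform variable and set the link to one if the draw is at most $\pi_e$. This chain is reversible for $P_{\beta_n}$, with Dirichlet form $\sum_eE[s_e(\partial_eF)^2]$.

Run two copies $X(r),\tilde X(r)$ from independent stationary states, with the same clocks and draws. Run also a process $X^+(r)$ that uses the threshold $p+\eta$ in place of $\pi_e$, started from its stationary Erdős–Rényi law. Call time $r$ good if:

- $X(r)\le X^+(r)$ and $\tilde X(r)\le X^+(r)$;
- all conditional probabilities at $X(r)$ and $\tilde X(r)$ are within $\eta$ of $p$;
- for each $k$, every row sum of $S_k(X^+(r))$ is at most $2m_k(m_k-1)(p+\eta)^{m_k-2}+\eta$.

Let $r_0=\log^2n$ and fix $r\in[r_0,2r_0]$. The first condition holds if every clock has rung and no update used a threshold above $p+\eta$. By stationarity and Lemma 3, the expected number of such updates is at most $4r_0N\exp(-cn)$. The second condition is covered by Lemma 3. The third fails with probability at most $\exp(-cn)$ by the bounded differences inequality, because flipping $f$ changes row sum $e$ by at most $C\kappa_{ef}$. Time $r$ is thus good except with probability $CN\exp(-r_0)$.

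Let $d(r)$ be the Hamming distance between the two copies. At a good time, pass from one copy to the other a link at a time. Every intermediate graph lies below $X^+(r)$, and the entries of $S_k$ are increasing in $x$. Also $\Lambda'\le s+\eta$ on the relevant interval. Therefore
$$\sum_e|\pi_e(X(r))-\pi_e(\tilde X(r))|\le\big(2s\varphi_\beta''(p)+C\eta+o(1)\big)d(r)\le(1-\gamma)d(r),$$
for some $\gamma\in(0,1)$ and small $\eta$. It follows that
$$\frac{d}{dr}Ed(r)\le-\gamma Ed(r)+CN^2\exp(-r_0)\qquad\text{on }[r_0,2r_0].$$
Hence $Ed(2r_0)\le Cn^4\exp(-\gamma r_0)$. If $\mathcal P_r$ is the transition semigroup, Jensen's inequality gives
$$\operatorname{Var}(\mathcal P_{2r_0}F)\le\tfrac12E\big[F(X(2r_0))-F(\tilde X(2r_0))\big]^2\le Cn^4\exp(-\gamma r_0)\max F^2 .$$

Expand $F-EF$ in eigenfunctions of the negative generator. The part with eigenvalues below $\gamma/8$ has variance at most $\exp(\gamma r_0/2)\operatorname{Var}(\mathcal P_{2r_0}F)$, which is eventually below $n^{-20}\max F^2$. The other part has variance at most $8/\gamma$ times the Dirichlet form. ∎

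Every function to which we apply Lemma 4 is $O(n^2)$, so its last term is negligible. Put $\xi=X-p\iota$ and
$$\Xi=\sum_e\xi_e,\qquad W=\frac1n\sum_{\text{two-stars }\{e,f\}}\xi_e\xi_f,\qquad V=\frac1n\sum_{\text{triangles }\{e,f,h\}}\xi_e\xi_f\xi_h ,$$
where the sums run over the complete graph. Let $D=\nabla W$ and $Q=\nabla V$. Define $R_k$ by
$$T_k=2m_kp^{m_k-1}\,\Xi+2w_kp^{m_k-2}\,W+6\tau_kp^{m_k-3}\,V+R_k. \tag{A.7}$$
Expansions of this kind go back to Janson (1994) for independent links. Fang et al. (2025) use them for ERGMs in the subcritical region.

**Lemma 5.** *(i) For fixed $m$, any $m$ distinct links are all present with probability $p^m+O(1/n)$.*

*(ii) $ED_e^2+EQ_e^2\le C/n$, $\ E\Xi^2\le Cn^2$ and $\operatorname{Var}W+\operatorname{Var}V\le Cn$.*

*(iii) $\sum_{e,f}E(\partial_e\partial_fR_k)^2+E|\nabla R_k|^2+\operatorname{Var}R_k\le C$.*

**Proof of Lemma 5:** Take a fixed graph with some vertices, the roots, placed at given nodes and with no edge between roots. Its *rooted density* is the average, over injective placements of the other vertices, of the product of the required links. Flipping $f$ changes it by $O(1/n)$ if $f$ touches a root, and by $O(n^{-2})$ otherwise. By Lemma 4 its variance is $O(1/n)$. The same argument applies to $\pi_e$, $(\Delta\beta_n)_e$, $D_e$ and $Q_e$.

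Let $\mu(H)$ be the probability that a given copy of $H$ is present, and let $\bar p=EX_e$. Root $H$ at an edge $e$, and let $M$ be the rooted density of $H-e$. By exchangeability and Cauchy–Schwarz,
$$\mu(H)=E[X_eM]=E[\pi_eM]=\bar p\,\mu(H-e)+O(1/n).$$
Induction gives $\mu(H)=\bar p^{\,m}+O(1/n)$ when $H$ has $m$ edges. A second-order expansion of $\Lambda$ now gives
$$\bar p=\Lambda(2\varphi_{\beta_n}'(\bar p))+O(1/n).$$
By admissibility, $p$ satisfies the same relation. Lemma 3 gives $\bar p\to p$, and the derivative of $q-\Lambda(2\varphi_{\beta_n}'(q))$ is bounded away from zero near $p$. Hence $\bar p=p+O(1/n)$, which proves (i).

By (i), $E\xi_e$, $ED_e$ and $EQ_e$ are $O(1/n)$. The variance bounds above and Lemma 4 give (ii).

For (iii), let $e\sim f$ and $h=e\triangle f$. Exactly $3\tau_k$ two-stars of $H_k$ lie in triangles, and each two-star maps onto $\{e,f\}$ in two ways. Up to a factor $1+O(1/n)$, the quantity $n(S_k)_{ef}$ is thus a sum of $2(w_k-3\tau_k)$ rooted densities with $m_k-2$ edges, plus $X_h$ times a sum of $6\tau_k$ rooted densities with $m_k-3$ edges. Consequently
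$$n(S_k)_{ef}=2w_kp^{m_k-2}+6\tau_kp^{m_k-3}\xi_h+O_{L^2}(n^{-1/2}).$$
Since $n\partial_e\partial_fW=1$ and $n\partial_e\partial_fV=\xi_h$, we obtain $E(\partial_e\partial_fR_k)^2\le Cn^{-3}$. For disjoint pairs, (A.1) gives the bound $Cn^{-4}$. This bounds the first term in (iii).

Lemma 4 then gives $\operatorname{Var}(\partial_eR_k)\le Cn^{-2}$, and (i) gives $E\partial_eR_k=O(1/n)$. Thus $E|\nabla R_k|^2\le C$. One more use of Lemma 4 bounds $\operatorname{Var}R_k$. ∎

For the limit theory, define
$$(Y_0,Y_1,Y_2)=\Big(\frac\Xi n,\frac W{\sqrt n},\frac V{\sqrt n}\Big),\qquad g^{(j)}=\nabla Y_j,\qquad Z_j=u'g^{(j)},$$
$$(\sigma_0,\sigma_1,\sigma_2)=\Big(\frac s2,\frac{s^2}\rho,\frac{s^3}2\Big),\qquad(\lambda_0,\lambda_1,\lambda_2)=\big(1-2s\varphi_\beta''(p),\ 2\rho,\ 3\big).$$

**Lemma 6.** *Under $P_\beta$:*

*(i) $s\,g^{(j)\prime}g^{(l)}\to\sigma_j1\{j=l\}$ in $L^1$;*

*(ii) $Y_j-EY_j-Z_j/\lambda_j\to0$ in $L^2$;*

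*(iii) $(Z_0,Z_1,Z_2)\overset d\to\mathcal N(0,\mathrm{diag}(\sigma_j\lambda_j))$.*

**Proof of Lemma 6:** Write $g\approx\bar g$ if $E|g-\bar g|^2\to0$. Lemma 4, applied to $D_e^2$ and $Q_e^2$, gives $E(g_e^{(j)})^4\le Cn^{-4}$. Hence $E|g^{(j)}|^4\le C$. A matrix whose norm is bounded and $o_p(1)$ therefore maps $g^{(j)}$ to a vector $\approx0$.

*Step 1: the regressors are granular instruments.* Let $A$ and $B$ be the matrices of second differences of $W$ and $V$. Their entries are $1/n$ and $\xi_{e\triangle f}/n$ for $e\sim f$, and zero otherwise. Thus $D=A\xi$ and $2Q=B\xi$.

Let $\hat\xi$ be $\xi$ arranged as a symmetric $n\times n$ matrix with zero diagonal. Lemma 5(i) gives $E\operatorname{tr}\hat\xi^4=O(n^3)$, so $\|\hat\xi\|=o_p(n)$. Grouping adjacent pairs by their shared node gives $\|B\|\le2\|\hat\xi\|/n=o_p(1)$.

The matrix $A$ has eigenvalue $2-4/n$ on $\iota$, and its other eigenvalues are $1-4/n$ and $-2/n$. Hence $|(A^2-A)\xi|\le C|\Xi|/n+C$.

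Each entry of $AQ$ has mean $O(1/n)$. Its difference $\partial_f(AQ)_e=(AB)_{ef}$ is $O(n^{-2})$ for disjoint pairs. For other pairs it is $n^{-2}$ times a sum of at most two row sums of $\hat\xi$ and a bounded term. These row sums have second moment $O(n)$ by Lemmas 4 and 5(i). Lemma 4 therefore gives $E|AQ|^2\le C$.

Finally, $\iota'D=(2-4/n)\Xi$ and $\iota'AQ=(2-4/n)\iota'Q$. Together these facts give
$$Ag^{(1)}\approx g^{(1)},\qquad Ag^{(2)}\approx0,\qquad Bg^{(j)}\approx0,\qquad g^{(0)\prime}g^{(1)}\approx0,\qquad g^{(0)\prime}g^{(2)}\approx0. \tag{A.8}$$
By (A.7), $\Delta\beta=2\varphi_\beta'(p)\iota+aD+bQ+\sum_k\beta_k\nabla R_k$. The mean value theorem and Lemmas 3 and 5 give
$$(\pi-p\iota)/\sqrt n\approx s(ag^{(1)}+bg^{(2)}).$$
Since $u=\xi-(\pi-p\iota)$, we conclude that
$$Au/\sqrt n\approx\rho\,g^{(1)},\qquad Bu/\sqrt n\approx2g^{(2)}. \tag{A.9}$$

*Step 2: proof of (i).* Apply Lemma 1 to $Ag^{(1)}$, $Ag^{(2)}$ and $Bg^{(2)}$. Its right side is bounded in each case. With (A.9), we obtain, up to errors vanishing in $L^1$,
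$$\rho|g^{(1)}|^2=\frac1n\sum_fs_f(A^2)_{ff},\qquad \rho\,g^{(1)\prime}g^{(2)}=\frac1n\sum_fs_f(AB)_{ff},\qquad 2|g^{(2)}|^2=\frac1n\sum_fs_f(B^2)_{ff}.$$
Here $(A^2)_{ff}=2(n-2)/n^2$, $(AB)_{ff}=D_f/n$ and $(B^2)_{ff}=n^{-2}\sum_{h\sim f}\xi_h^2$. Also $|\xi|^2=Ns+(1-2p)\Xi$. By Lemmas 3 and 5, the three limits are $s$, $0$ and $s^2$. Together with (A.8) and $|g^{(0)}|^2\to1/2$, this proves (i).

*Step 3: the feedback matrix.* Let $\Pi_{fe}=\partial_f\pi_e=(S_\beta)_{fe}(s_e+O(1/n))$. By Lemma 3, $\|\Pi-sS_\beta\|$ is bounded and $o_p(1)$. Let $S^\circ$ be the multilinear expression for $S_\beta$ evaluated at $x=p\iota$. We claim that $(S_\beta-S^\circ)g^{(j)}\approx0$.

An entry of $S_\beta$ is $\kappa_{ef}$ times a bounded linear combination of terms. Each term is a rooted density multiplied by links among the nodes of $e\cup f$. First replace every rooted density by its limit. The error matrix $\mathcal E$ satisfies $|\mathcal E_{ef}|\le C\kappa_{ef}$ and $E\mathcal E_{ef}^2\le C\kappa_{ef}^2/n$. By Cauchy–Schwarz,
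$$E|\mathcal Eg^{(j)}|^2\le C\sum_{e,f}E\big[|\mathcal E_{fe}|(g^{(j)}_e)^2\big]=O(n^{-1/2}).$$

Next write each remaining link as $p+\xi$. For adjacent pairs, the terms containing $\xi$ form a bounded multiple of $B$. For disjoint pairs $\{i,i'\},\{l,l'\}$, each such term is $n^{-2}\xi_{il}$ times bounded factors indexed by $il'$, $i'l$ and $i'l'$. In the associated bilinear form, fix $i',l'$ and bound the sum over $i,l$ using $\|\hat\xi\|$. Cauchy–Schwarz over $i',l'$ then bounds the operator norm by $C\|\hat\xi\|/n=o_p(1)$. This proves the claim.

The row sums of $S^\circ$ are equal and tend to $2\varphi_\beta''(p)$. Moreover, $S^\circ=aA+c_n\iota\iota'+O(1/n)$ in operator norm, with $c_n=O(n^{-2})$. By (A.8),
$$\Pi g^{(0)}\approx2s\varphi_\beta''(p)g^{(0)},\qquad\Pi g^{(1)}\approx sa\,g^{(1)},\qquad\Pi g^{(2)}\approx0. \tag{A.10}$$

*Step 4: proof of (ii) and (iii).* Apply (A.2) to $g^{(j)}$. Replacing $g_e^{\oplus f}$ by $g_e$ changes each coordinate by $O(n^{-3/2})$. For $j=0,1,2$, the first term of (A.2) is the vector $0$, $Au/\sqrt n$ and $Bu/\sqrt n$, respectively. Thus (A.9) and (A.10) give
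$$\nabla Z_j\approx\lambda_jg^{(j)}=\lambda_j\nabla Y_j .$$
Since $EZ_j=0$, Lemma 4 proves (ii).

Let $Z=\sum_j\alpha_jZ_j$, $g=\sum_j\alpha_jg^{(j)}$ and $\chi(y)=E\exp(iyZ)$. By (A.2), $|\partial_eZ|\le Cn^{-1/2}$. Using (2) and Taylor's formula, locally uniformly in $y$,
$$\chi'(y)=i\sum_eE\big[s_eg_e\,\partial_e\exp(iyZ)\big]=-y\,E\Big[\exp(iyZ)\sum_es_eg_e\partial_eZ\Big]+O\big(n^{-1/2}E[|g||\nabla Z|]\big).$$
The error tends to zero. By (i) and Lemma 3, the inner sum tends to $\sum_j\alpha_j^2\sigma_j\lambda_j$ in $L^1$. Solving the resulting differential equation with $\chi(0)=1$ proves (iii). ∎

**Proof of Theorem 2:** For $\omega\in\mathbb R^K$, define $v_n$ by $(v_n)_-=\omega_-/\sqrt n$ and $2\varphi_{v_n}'(p)=\omega_1/n$. Put $\alpha_0=\omega_1$ and $(\alpha_1,\alpha_2)'=\Gamma\omega_-$. Under Assumption 1, the map $\omega\mapsto\alpha$ is injective. By (A.7),
$$v_n'T=\sum_j\alpha_jY_j+\sum_kv_{n,k}R_k,\qquad |v_n|=O(n^{-1/2}).$$
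Lemmas 1 and 5 give $u'\nabla R_k=O_p(1)$. The entries of $\Delta v_n$ are uniformly $O(n^{-1/2})$. Taylor's formula and Lemmas 3 and 6 thus give
$$\ell(\beta+v_n)-\ell(\beta)=\sum_j\big(\alpha_jZ_j-\tfrac12\sigma_j\alpha_j^2\big)+o_p(1). \tag{A.11}$$

For the likelihood, let $\Psi_n(r)=\log E\exp\{rv_n'(T-ET)\}$. Then $\Psi_n(0)=\Psi_n'(0)=0$ and $\Psi_n''(r)=\operatorname{Var}_{\beta+rv_n}(v_n'T)$. Every sequence $\beta+r_nv_n$ with $r_n\in[0,2]$ is admissible, so Lemma 5 bounds $\Psi_n''$ uniformly on $[0,2]$. Hence $\exp\{v_n'(T-ET)\}$ is bounded in $L^2$. Lemma 6 now gives $\Psi_n(1)\to\frac12\sum_j\alpha_j^2\sigma_j/\lambda_j$, and
$$\log\frac{P_{\beta+v_n}(X)}{P_\beta(X)}=\sum_j\frac1{\lambda_j}\big(\alpha_jZ_j-\tfrac12\sigma_j\alpha_j^2\big)+o_p(1). \tag{A.12}$$
This is local asymptotic normality, with information $\mathrm{diag}(\sigma_0/\lambda_0,\mathcal I)$ for $\omega$.

The left sides of (A.11) and (A.12) are concave in $\omega$. The right sides are strictly concave quadratics with tight linear terms. By the convexity argument of Pollard (1991), each maximizer exists with probability tending to one and differs by $o_p(1)$ from the maximizer of its quadratic. The coordinate $\omega_1$ separates and is $O_p(1)$. Lemma 6(iii) gives the stated laws for $\omega_-$. ∎

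**Proof of Theorem 3:** Suppose $\theta(\beta)=\theta(\beta^*)$, and put $v=\beta^*-\beta$. Since $L_\beta$ is affine in $\beta$, every point of the segment joining the two parameters is regular with the same $p$. Equality of $p$, $a$ and $b$ cancels the three leading terms in (A.7), so $v'T=\sum_kv_kR_k$.

Every convergent sequence in the segment is admissible. By compactness, Lemma 5(iii) holds uniformly on the segment. Therefore
$$\mathrm{KL}(P_\beta\|P_{\beta^*})+\mathrm{KL}(P_{\beta^*}\|P_\beta)=v'(E_{\beta^*}T-E_\beta T)=\int_0^1\operatorname{Var}_{\beta+rv}(v'T)\,dr\le C .$$
For any event $\mathcal D$, the data processing inequality gives
$$P_{\beta^*}(\mathcal D)\log\frac1{P_\beta(\mathcal D)}\le C+\log2.$$
The same holds with the parameters exchanged. This proves (i).

For (ii), take $\Theta$ containing both parameters. The uniformity used in Lemma 3 and (A.6) give $t_k\overset p\to p^{m_k}$. By Theorem 1(i), the statistic
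$$\Big(t_1,\ \ 2t_1^{-2}\sum_k\hat\beta_kw_kt_k,\ \ 6t_1^{-3}\sum_k\hat\beta_k\tau_kt_k\Big)$$
is consistent for $\theta$ under either law. Choose the parameter whose value of $\theta$ is closer to it. ∎

**Proof of Corollary 1:** Sufficiency is Theorem 1. For necessity, take a regular $\beta$ with $\beta_2,\dots,\beta_K>0$, which exists by Remark 1. Let $v$ lie in the kernel of $J\,\mathrm{diag}(p^{m_k})$, a space of dimension $K-\operatorname{rank}J$.

Then $\varphi_v'(p)=0$, so $|\varphi_v(q)-\varphi_v(p)|\le C|v|(q-p)^2$. Regularity gives $L_\beta(q)\le L_\beta(p)-c(q-p)^2$ on $[0,1]$. For small $v$, the parameter $\beta+v$ is therefore regular with the same $p$, and hence with the same $\theta$.

By Theorem 3, all these laws are mutually contiguous. An estimator that converges in probability under one of them has the same limit under the others. It cannot be consistent at two of them. ∎

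## References

Banafti, S. and T.-H. Lee (2022). Inferential theory for granular instrumental variables in high dimensions. arXiv:2201.06605.

Bhamidi, S., G. Bresler and A. Sly (2011). Mixing time of exponential random graphs. *Annals of Applied Probability* 21.

Bresler, G. and D. Nagaraj (2018). Optimal single sample tests for structured versus unstructured network data. *Conference on Learning Theory*.

Bresler, G., D. Nagaraj and E. Nichani (2024). Metastable mixing of Markov chains: efficiently sampling low temperature exponential random graphs. *Annals of Applied Probability* 34.

Chatterjee, S. (2007). Estimation in spin glasses: a first step. *Annals of Statistics* 35.

Chatterjee, S. and P. Diaconis (2013). Estimating and understanding exponential random graph models. *Annals of Statistics* 41.

Dagan, Y., C. Daskalakis, N. Dikkala and A. V. Kandiros (2021). Learning Ising models from one or multiple samples. *Symposium on Theory of Computing*.

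Deb, N. (2025). Pivotal CLTs for pseudolikelihood via conditional centering in dependent random fields. Preprint.

Fang, X., S.-H. Liu, Z. Su and X. Wang (2025). Conditional central limit theorems for exponential random graphs. Preprint.

Frank, O. and D. Strauss (1986). Markov graphs. *Journal of the American Statistical Association* 81.

Gabaix, X. and R. Koijen (2024). Granular instrumental variables. *Journal of Political Economy* 132.

Ganguly, S. and K. Nam (2024). Sub-critical exponential random graphs: concentration of measure and some applications. *Transactions of the American Mathematical Society* 377.

Ghosal, P. and S. Mukherjee (2020). Joint estimation of parameters in Ising model. *Annals of Statistics* 48.

Hahn, J., N. He, Z. Liao and W. Zhou (2026). Granular instrumental variables: estimation and inference. arXiv:2606.14057.

Janson, S. (1994). Orthogonal decompositions and functional limit theorems for random graph statistics. *Memoirs of the American Mathematical Society* 111.

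Mele, A. (2017). A structural model of dense network formation. *Econometrica* 85.

Mukherjee, S. and Y. Xu (2023). Statistics of the two star ERGM. *Bernoulli* 29.

Pollard, D. (1991). Asymptotics for least absolute deviation regression estimators. *Econometric Theory* 7.

Ramachandran, G. G. (2026). Inference with granular instruments in large panels. arXiv:2607.02095.

Schweinberger, M. and J. Stewart (2020). Concentration and consistency results for canonical and curved exponential-family models of random graphs. *Annals of Statistics* 48.

Shalizi, C. R. and A. Rinaldo (2013). Consistency under sampling of exponential random graph models. *Annals of Statistics* 41.

Strauss, D. and M. Ikeda (1990). Pseudolikelihood estimation for social networks. *Journal of the American Statistical Association* 85.

van Duijn, M., K. Gile and M. Handcock (2009). A framework for the comparison of maximum pseudo-likelihood and maximum likelihood estimation of exponential family random graph models. *Social Networks* 31.

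Winstein, V. (2025). Concentration via metastable mixing, with applications to the supercritical exponential random graph model. Preprint.
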